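\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{tma}{Theorem}[section]
\newtheorem{lema}[tma]{Lemma}
\newtheorem{prop}[tma]{Proposition}
\newtheorem{defi}[tma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\Large\bf Thick points and cover times of the fractional Brownian motion in the critical dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We consider the fractional Brownian motion from $\R^N$ to $\R^d$ with Hurst parameter $H=N/d$, the value at which the local time ceases to exist. We find the almost sure asymptotics of the largest occupation measure of a small ball, the Hausdorff dimension of the sets of thick points, and the almost sure asymptotics of the time needed to cover the torus. All the constants are explicit. These results were known for the planar Brownian motion, by the theorems of Dembo, Peres, Rosen and Zeitouni. Our proof uses local nondeterminism in place of the Markov property.
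\end{abstract}

\section{Introduction}

The purpose of this work is to describe the most visited and the last visited places of a fractional Brownian motion in its critical dimension.

A fractional Brownian motion $X=\{X(t),\,t\in\R^N\}$ with values in $\R^d$ and Hurst parameter $H\in(0,1)$ is a continuous centered Gaussian field, null at $0$, whose coordinates are independent and satisfy
$$E\big(X^i(t)-X^i(t')\big)^2=|t-t'|^{2H}.$$
Let $\mu$ be its occupation measure on $[0,1]^N$. If $Hd<N$, then $\mu$ has a continuous density, the local time (see \cite{berman} and \cite{pitt}). We will always be in the critical case
$$Hd=N,$$
in which the range of $X$ has Lebesgue measure zero (see \cite{talagrand}). The planar Brownian motion corresponds to $N=1$, $d=2$.

For the planar Brownian motion, Dembo, Peres, Rosen and Zeitouni proved in \cite{dprz1} that $\sup_x\mu(B(x,\eps))\sim2\eps^2\log^2\eps$, computed the dimension of the thick points, and deduced the conjecture of Erd\H{o}s and Taylor on the most visited site of the planar random walk. In \cite{dprz2} they proved that the time needed to come within $\eps$ of every point of the torus is equivalent to $\frac2\pi\log^2\eps$, and deduced a conjecture of Aldous. There are many later refinements (see, for instance, \cite{bk} and \cite{jego}), and a version for the thick points of the Cauchy process \cite{daviaud}. These works rely on the Markov property, through excursions between concentric circles or through isomorphism theorems.

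It is natural to ask what happens for the other critical pairs $(N,d)$, where these tools are not available. What is known there concerns typical points. K\^ono \cite{kono} proved, for $N=1$, an exponential limit law for the time spent near a fixed point. Talagrand \cite{talagrand} bounded the Hausdorff measure of the range and showed that points are polar, and \cite{hlx} is a recent study of critical polarity. The usual moment estimates suggest the order $\eps^d\log^2\eps$ for the maximum, but they contain the constant of local nondeterminism, which is not sharp. To our knowledge, the limit, the dimension of the thick points and the cover time have not been determined for any critical pair other than $(1,2)$.

We solve the three problems for all integers $d>N\ge1$. Let $\omega_n$ be the volume of the unit ball of $\R^n$, and put
\begin{equation}\label{const}
\kappa=\frac{d\,\omega_N}{2(2\pi)^{d/2}},\qquad a_*=d\kappa .
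\end{equation}
We prove in Theorem \ref{thick} that, almost surely,
$$\lim_{\eps\to0}\ \sup_{x\in\R^d}\frac{\mu(B(x,\eps))}{\omega_d\,\eps^d\log^2\eps}=a_*,$$
and that, for each $0<a\le a_*$, almost surely,
$$\dim\Big\{x:\ \lim_{\eps\to0}\frac{\mu(B(x,\eps))}{\omega_d\,\eps^d\log^2\eps}=a\Big\}=d\Big(1-\frac a{a_*}\Big).$$
We prove in Theorem \ref{cover} that the $\eps$-cover time of $\T^d=\R^d/\Z^d$ is almost surely equivalent to $a_*\log^2\eps$. For $N=1$ and $d=2$ we have $a_*=2/\pi$, in agreement with \cite{dprz1} and \cite{dprz2}.

Our starting point is the method used by Jolis and Viles \cite{jv} to prove that the law of the local time is continuous in $H$. They carry out Berman's moment estimates with constants that are uniform over a family of Gaussian processes, and they exploit the fact that increments of very different lengths are almost uncorrelated. We apply both ideas to the family obtained by conditioning $X$ on its large scales. The first gives uniform bounds for all the moments of a regularized local time, and the second gives the exact order of its variance, with the constant. Together they show that, as the scale decreases, the square root of the regularized local time has the deviations of a branching random walk. For the Brownian motion this picture is known (see \cite{bk} and \cite{jego}). We also borrow three tools: a decomposition into independent scales, as in the theory of multiplicative chaos \cite{kahane}, an induction of Dobrushin \cite{dobrushin}, and the multiscale second moment method in the form given by Kistler \cite{kistler}.

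Section 2 contains the definitions and some auxiliary results. In Section 3 we estimate the exponential moments of the regularized local times and deduce the upper bounds. In Section 4 we construct thick points and unvisited balls, and obtain the two theorems. A lemma on locally dependent variables is proved in the Appendix.

\section{Preliminaries}

We treat the two state spaces $M=\R^d$ and $M=\T^d$ together. In the second case, points of $\R^d$ are projected on the torus without further mention. Balls are closed, and $\dim$ is the Hausdorff dimension.

\begin{defi}
The occupation measure of $X$ on a cube $D=[0,T]^N$ is
$$\mu(A)=\int_D1_{\{X(t)\in A\}}\,dt,\qquad A\in\mathcal B(M).$$
We write $m_\eps(x)=\mu(B(x,\eps))/(\omega_d\eps^d)$. A point $x$ is $a$-thick if $m_\eps(x)/\log^2\eps\to a$ as $\eps\to0$.
\end{defi}

\begin{defi}
The cover time $\mathcal C_\eps$ is the infimum of the volumes $T^N$ for which $X([0,T]^N)$ meets every ball of radius $\eps$ of $\T^d$.
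\end{defi}

Choose a nonzero radial function $\psi\in\mathcal C_c^\infty(\R^N)$ and let $\Psi=\psi*\psi$. After dilating $\psi$ and multiplying it by a constant, we have
\begin{equation}\label{norm}
\Psi(0)=2H,\qquad 2\int_0^\infty u^{2H-1}\big(\Psi(0)-\Psi(h/u)\big)\,du=|h|^{2H}.
\end{equation}
Indeed, the integral converges and is a positive multiple of $|h|^{2H}$, and a dilation that preserves $\|\psi\|_2$ changes this multiple at will. Fix $R\ge1$ such that $\psi$ vanishes outside $B(0,R/2)$.

Fix also $s_0\le0$, and put $b_s=e^{-s/H}$, so that $b_s^N=e^{-ds}$. Let $W$ be an $\R^d$-valued white noise on $(0,\infty)\times\R^N$. For $s_0\le s\le\infty$ define
$$X_s(t)=\int_{b_s}^\infty\!\int_{\R^N}u^{H-\frac{N+1}2}\Big[\psi\Big(\frac{t-\tau}u\Big)-1_{\{u>b_{s_0}\}}\psi\Big(\frac{-\tau}u\Big)\Big]W(du,d\tau).$$
By (\ref{norm}), $X_\infty-X_\infty(0)$ is a fractional Brownian motion. Our two theorems are not affected by adding a random constant to the path, so from now on $X=X_\infty$.

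Let $\F_s$ be generated by the noise on $\{u>b_s\}$, and write $E_s$ and $P_s$ for conditioning on $\F_s$. For $s<s'\le\infty$, the field $X_{s'}-X_s$ is stationary and independent of $\F_s$. Each of its coordinates has covariance
$$\int_{b_{s'}}^{b_s}u^{2H-1}\Psi(h/u)\,du$$
and variance $e^{-2s}-e^{-2s'}$. The restrictions of the family $(X_{s'}-X_s)_{s'>s}$ to two sets at distance at least $Rb_s$ are independent, because they use disjoint parts of the noise.

\begin{defi}
Let $p_s$ be the density on $M$ of the law $\mathcal N(0,e^{-2s}I_d)$. The regularized local time at scale $s$ is
$$\ell_s(x)=\int_Dp_s(x-X_s(t))\,dt .$$
\end{defi}

Notice that $E_s\mu(A)=\int_A\ell_s(x)\,dx$, and that $\ell_s(x)$ is a martingale in $s$.

\medskip
The following conventions hold in the whole paper. The letter $L$ denotes a large parameter, and
$$\Lambda=L^{1/10}.$$
If $M=\R^d$ we take $D=[0,1]^N$. If $M=\T^d$ we allow any volume $1\le|D|\le L^3$. The constants $c$, $C$ and the terms $o(1)$, as $L\to\infty$, may depend on $N$, $d$, $\psi$, $s_0$ and on parameters declared fixed. They do not depend on $D$, on the scale, on the point of $M$ or on the realization of the noise.

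A quantity is \emph{negligible} if it is $O(\exp(-cL^{5/4}))$ for some $c>0$, and $\nu$ stands for any such quantity. An event is negligible if its probability is. A union of $e^{CL}$ negligible events is negligible. By Markov's inequality, the conditional probability of a negligible event is negligible outside a negligible event.

\begin{lema}\label{reg}
Let $s_0\le s\le3L$.
\begin{enumerate}[(i)]
\item Outside a negligible event, for all $t,t'\in D$,
\begin{align}
|X(t)-X_s(t)|&\le Le^{-s},\label{G1}\\
|X_s(t)-X_s(t')|&\le Le^{-s}\,|t-t'|/b_s.\label{G2}
\end{align}
\item If $\dist(z,0)>Le^{-s}$, then $p_s(z)$ is negligible. If $\dist(z,z')\le2L^{-3}e^{-s}$, then
\begin{equation}\label{cont}
p_s(z')=(1+O(L^{-2}))\,p_s(z)+\nu,\qquad \ell_s(z')=(1+O(L^{-2}))\,\ell_s(z)+\nu.
\end{equation}
\item If $M=\R^d$ then, outside a negligible event, the supremum and the integral of $\ell_s$ on the complement of $B(0,L^2)$ are negligible.
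\end{enumerate}
\end{lema}

\begin{proof}
The Gaussian fields $e^s(X-X_s)(b_s\,\cdot)$ and $e^sb_s(\nabla X_s)(b_s\,\cdot)$ are continuous and stationary, and their laws do not depend on $s$. Their suprema on a unit cube have Gaussian tails, and $D/b_s$ is covered by $e^{CL}$ unit cubes. This gives (i).

The Gaussian density on $\R^d$ is negligible outside $B(0,Le^{-s})$, even after summing over a translate of $\Z^d$. On $B(0,2Le^{-s})$ the gradient of its logarithm is at most $2Le^s$. This gives (ii). Finally, (iii) follows from (\ref{G1}), since the event $\{\sup_{[0,1]^N}|X|>L\}$ is negligible.
\end{proof}

For a given $L$, each argument below uses only a deterministic set of polynomially many scales. Hence (\ref{G1}) and (\ref{G2}) hold at all of them outside a negligible event, which does not depend on any point of $M$.

The next lemma is a standard form of the cluster expansion. We prove it in the Appendix.

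\begin{lema}\label{cluster}
Let $(\eta_Q)$ be complex random variables indexed by the vertices of a finite graph with degrees at most $\Delta$, where $\Delta\ge2$. Suppose that products of distinct $\eta_Q$ are integrable, and that the subfamilies indexed by two disjoint sets not joined by an edge are independent. There exist $q_0,C_0>0$, depending only on $\Delta$, with the following property. Assume that there are numbers $e_Q\in[0,q_0]$ such that
$$\Big|E\prod_{Q'\in\Gamma}\eta_{Q'}\Big|\le e_Q\,q_0^{|\Gamma|-1}$$
for every connected set $\Gamma$ and every $Q\in\Gamma$. Then $\Xi(S)=E\prod_{Q\in S}(1+\eta_Q)$ is nonzero for every set $S$ of vertices, and
$$\Big|\frac{\Xi(S)}{\Xi(S\setminus\{Q\})}-1\Big|\le C_0e_Q\le\frac12,\qquad Q\in S.$$
\end{lema}

We will also use a particular case of the G\"artner--Ellis theorem (Theorem 2.3.6 of \cite{dz}).

\begin{tma}\label{GE}
Let $U_n$ be real random variables and $\Lambda_n\to\infty$. Suppose that $\Lambda_n^{-1}\log Ee^{\alpha U_n}\to\kappa\alpha^2/4$ for every $\alpha\in\R$. Then, for every interval $J$ with nonempty interior,
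$$\Lambda_n^{-1}\log P(U_n/\Lambda_n\in J)\longrightarrow-\inf_{w\in J}w^2/\kappa .$$
\end{tma}

\section{Exponential moments of the regularized local times. Upper bounds}

All our results rest on the following estimate.

\begin{tma}\label{laplace}
Let $s_0\le s\le2L$, $\Lambda\le\lambda\le\Lambda^2$ and $x\in M$, and let $\theta\in\R$ satisfy $|\theta|\lambda\le\Lambda^{-1/2}$. Uniformly in these parameters:
\begin{enumerate}[a)]
\item $\log E_s\,e^{\theta\ell_{s+\lambda}(x)}\le\big(\theta+(\kappa+o(1))\lambda\theta^2\big)\ell_s(x)$.
\item If (\ref{G2}) holds at scale $s$, then $\log E_s\,e^{\theta\ell_{s+\lambda}(x)}\ge\big(\theta+(\kappa-o(1))\lambda\theta^2\big)\ell_s(x)-\nu$.
\end{enumerate}
\end{tma}

\begin{proof}
We condition on $\F_s$, so that $f=X_s$ is a deterministic function. Write
$$Y=X_{s+\lambda}-X_s,\quad b=b_s,\quad b'=b_{s+\lambda},\quad \ell=\ell_s(x),\quad \ell'=\ell_{s+\lambda}(x).$$

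\emph{Step 1. Local nondeterminism.} Given $t_1,\dots,t_n\in D$, let $G_i=Y(t_i)+e^{-s-\lambda}\zeta_i$, where the $\zeta_i$ are standard Gaussian vectors, independent of each other and of $Y$. Then
$$q(t_1,\dots,t_n):=E\prod_{i=1}^np_{s+\lambda}\big(x-f(t_i)-Y(t_i)\big)$$
is the density on $M^n$ of $(f(t_i)+G_i)_{i\le n}$ at $(x,\dots,x)$. In particular $q(t)=p_s(x-f(t))$.

Let $\varrho_i=\min_{j<i}|t_i-t_j|$. The noise with $u<\varrho_i/R$ that enters in $Y(t_i)$ does not enter in $G_1,\dots,G_{i-1}$, and neither does $\zeta_i$. So, given these vectors, each coordinate of $G_i$ has conditional variance at least $\big(b'\vee(b\wedge\varrho_i/R)\big)^{2H}$. Since $Hd=N$, successive conditioning gives
\begin{equation}\label{lnd}
q(t_1,\dots,t_n)\le q(t_1)\prod_{i=2}^nC\Big(b^{-N}+\sum_{j<i}\frac{1_{\{|t_i-t_j|<Rb\}}}{(b'\vee|t_i-t_j|)^N}\Big).
\end{equation}
This holds on the torus as well, because the projection of $\mathcal N(z,\sigma^2I_d)$ has density at most $C\sigma^{-d}$ when $\sigma\le e^{-s_0}$.

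\emph{Step 2. Reduction to the variance.} Cut $D$ into blocks $Q$ by a grid of mesh $Rb$. Two blocks are neighbors if their closed grid cubes touch. Put
$$\xi_Q=\int_Qp_{s+\lambda}(x-f(t)-Y(t))\,dt,\qquad w_Q=E\xi_Q=\int_Qq(t)\,dt.$$
Then $\sum_Q\xi_Q=\ell'$, $\sum_Qw_Q=\ell$, and $w_Q\le Cb^Ne^{ds}=C$.

Let $\Gamma$ be a set of blocks, $Q_0\in\Gamma$, and let $n_Q\ge1$, $Q\in\Gamma$, be integers with sum $n$. Denote by $\bar n_Q$ the sum of the $n_{Q'}$ over $Q$ and its neighbors in $\Gamma$. We integrate (\ref{lnd}) with $n_Q$ variables in each block $Q$ and with $t_1\in Q_0$, beginning with $t_n$. As $\log(b/b')=\lambda/H$, a variable $t_i\in Q$ with $i\ge2$ contributes at most $C\lambda\bar n_Q$. Since $\bar n_Q^{\,n_Q}/n_Q!\le e^{\bar n_Q}$ and $\sum_Q\bar n_Q\le3^Nn$, we obtain
$$E\prod_{Q\in\Gamma}\frac{\xi_Q^{n_Q}}{n_Q!}\le w_{Q_0}(C\lambda)^{n-1}e^{3^Nn}.$$
Let $\theta$ be complex and $\eta_Q=e^{\theta\xi_Q}-1$. If $\lambda|\theta|$ is small, summing over the $n_Q$ gives
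$$E\prod_{Q\in\Gamma}|\eta_Q|\le E\prod_{Q\in\Gamma}\big(e^{|\theta|\xi_Q}-1\big)\le C|\theta|w_{Q_0}\,(C\lambda|\theta|)^{|\Gamma|-1}.$$
So there is a constant $\theta_0>0$ such that Lemma \ref{cluster} applies for $|\theta|\le\theta_0/\lambda$, with $e_Q=C|\theta|w_Q$. Remove the blocks one at a time and add the principal logarithms of the successive ratios. We see that $\log Ee^{\theta\ell'}$ is analytic in this disc, with modulus at most $C|\theta|\ell$. By Cauchy's estimates,
\begin{equation}\label{taylor}
\log Ee^{\theta\ell'}=\theta\ell+\frac{\theta^2}2\Var(\ell')+O(|\theta|^3\lambda^2\ell),\qquad|\theta|\le\frac{\theta_0}{2\lambda}.
\end{equation}
Under our hypothesis on $\theta$, the last term is $o(\lambda\theta^2\ell)$.

\emph{Step 3. Upper bound for the variance.} With $h=t'-t$, we have
$$\Var(\ell')=\iint_{t,t'\in D,\ |h|<Rb}\big(q(t,t')-q(t)q(t')\big)\,dt\,dt'.$$
The product term contributes $O(\ell)$. By (\ref{lnd}), the values of $h$ outside the annulus
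$$\mathcal A=\{b'e^{\sqrt\lambda}\le|h|\le be^{-\sqrt\lambda}\}$$
contribute $O(\sqrt\lambda\,\ell)$. Let $h\in\mathcal A$, and let $G,G'$ be the vectors of Step 1 for the points $t,t'$. Since $\Psi(h/u)=0$ for $u<b'$, each coordinate of $G'-G$ has variance
$$v=2\int_0^bu^{2H-1}\big(\Psi(0)-\Psi(h/u)\big)\,du=|h|^{2H}\big(1+O((|h|/b)^{2-2H})\big).$$
The coordinates of $G$ and $G'$ have variance $b^{2H}$. Hence, given $G=z$, the vector $G'$ has mean $(1-\frac12vb^{-2H})z$, and its coordinates are independent with variance
$$v\big(1-\tfrac14vb^{-2H}\big)=(1+o(1))|h|^{2H}.$$
This variance tends to $0$. So, on either state space,
$$q(t,t')\le(1+o(1))(2\pi)^{-d/2}|h|^{-N}q(t).$$
By (\ref{const}),
\begin{equation}\label{annulus}
(2\pi)^{-d/2}\int_{\mathcal A}|h|^{-N}dh=(2\pi)^{-d/2}N\omega_N\Big(\frac\lambda H-2\sqrt\lambda\Big)=(2\kappa+o(1))\lambda.
\end{equation}
Therefore $\Var(\ell')\le(2\kappa+o(1))\lambda\ell$, and (\ref{taylor}) gives a).

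\emph{Step 4. Lower bound for the variance.} Assume (\ref{G2}). The number $q(t)$ is the sum of the values of the density of $G$ at the representatives $z\in\R^d$ of $x-f(t)$; there is only one if $M=\R^d$. Those with $|z|>Lb^H$ give a negligible contribution. For any other, $z'=z+f(t)-f(t')$ is a representative of $x-f(t')$. If $h\in\mathcal A$, its distance to the conditional mean of $G'$ is at most
$$Lb^{H-1}|h|+Lvb^{-H}\le CL|h|^H\big((|h|/b)^{1-H}+(|h|/b)^H\big)=o(|h|^H),$$
because $|h|/b\le\exp(-L^{1/20})$. Thus
\begin{equation}\label{low}
q(t,t')\ge(1-o(1))(2\pi)^{-d/2}|h|^{-N}(q(t)-\nu),\qquad h\in\mathcal A.
\end{equation}
We have $t+\mathcal A\subset D$, unless $t$ lies in a layer of width $be^{-\sqrt\lambda}$ along a face of $D$. By (\ref{G2}) and (\ref{cont}), $q(t)\le2q(t'')+\nu$ whenever $t,t''\in D$ and $|t-t''|\le bL^{-4}$. Averaging over the inward translates of a layer by at most $bL^{-4}$, we find that the integral of $q$ on the layer is at most $CL^4e^{-\sqrt\lambda}\ell+\nu=o(\ell)+\nu$. Now (\ref{annulus}) and (\ref{low}) give $\Var(\ell')\ge(2\kappa-o(1))\lambda\ell-\nu$, and b) follows.
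\end{proof}

By iterating part a) we obtain the two tails that we need.

\begin{prop}\label{tails}
Fix $a>0$, $V>0$ and $\delta\in(0,1)$.
\begin{enumerate}[(i)]
\item If $M=\R^d$, then $P(\ell_L(x)\ge aL^2)\le\exp\big(-(a/\kappa-o(1))L\big)$.
\item If $M=\T^d$, $|D|=VL^2$ and $p_{s_0}\ge1-\delta$, then $P(\ell_L(x)\le1)\le\exp\big(-((1-\delta)V/\kappa-o(1))L\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $L-s_0=n\lambda$, with $n$ an integer and $\lambda\in[\Lambda,2\Lambda]$. Fix $\kappa'>\kappa$ and a real number $\alpha<1/\kappa'$, and put $\theta_j=\alpha/(L-\kappa'\alpha j\lambda)$ for $0\le j\le n$. Then $\theta_j=O(1/L)$ and
$$\theta_{j+1}-\theta_j=\kappa'\lambda\theta_j\theta_{j+1}=(\kappa'+o(1))\lambda\theta_j^2.$$
Applying Theorem \ref{laplace} a) $n$ times, we get
$$E_{s_0}e^{\alpha\ell_L(x)/L}\le e^{\theta_n\ell_{s_0}(x)},\qquad\theta_n=\frac{\alpha+o(1)}{(1-\kappa'\alpha)L}.$$
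In case (i), $\ell_{s_0}\le C$. We use Markov's inequality, and let $\alpha\uparrow1/\kappa'$ and $\kappa'\downarrow\kappa$. In case (ii), $\ell_{s_0}\ge(1-\delta)VL^2$. We do the same with $\alpha\to-\infty$.
\end{proof}

The next lemma allows us to pass from $\ell_L$ to the occupation measure.

\begin{lema}\label{compare}
Let $M=\R^d$. Outside a negligible event, for all $x\in\R^d$ and all $\eps$ such that $L+\Lambda\le\log(1/\eps)\le L+\Lambda^2/2$,
$$|m_\eps(x)-\ell_L(x)|\le CL^{-1/4}(\ell_L(x)+L^2).$$
\end{lema}

\begin{proof}
Let $s'=L+\Lambda^2$. Theorem \ref{laplace} a), with $\theta=\pm L^{-1/2}$, shows that for each $y$
\begin{align*}
P_L\big(|\ell_{s'}(y)-\ell_L(y)|&>L^{-1/4}(\ell_L(y)+L^2)\big)\\
&\le2\exp\big(-L^{-3/4}(\ell_L(y)+L^2)+CL^{-4/5}\ell_L(y)\big)\le2e^{-L^{5/4}}.
\end{align*}
We apply this on an $L^{-3}e^{-s'}$-net of $B(0,L^2)$ and use parts (ii) and (iii) of Lemma \ref{reg}. Since $\eps\le L^{-3}e^{-L}$, outside a negligible event we have
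\begin{equation}\label{flat}
|\ell_{s'}(y)-\ell_L(x)|\le CL^{-1/4}(\ell_L(x)+L^2)\qquad\text{whenever }|y-x|\le2\eps.
\end{equation}
Now $\ell_{s'}$ is the convolution of $p_{s'}$ with the occupation measure of $X_{s'}$. Put $\rho=2Le^{-s'}$, so that $\rho\le\eps/L$. By (\ref{G1}) at scale $s'$,
$$\int_{B(x,\eps-\rho)}\ell_{s'}(y)\,dy-\nu\le\mu(B(x,\eps))\le\int_{B(x,\eps+\rho)}\ell_{s'}(y)\,dy+\nu.$$
It remains to divide by $\omega_d\eps^d$ and to use (\ref{flat}).
\end{proof}

\begin{prop}\label{upper}
\begin{enumerate}[(i)]
\item Let $M=\R^d$ and $0<a\le a_*$. Almost surely,
$$\limsup_{\eps\to0}\sup_x\frac{m_\eps(x)}{\log^2\eps}\le a_*,\qquad\dim\Big\{x:\ \limsup_{\eps\to0}\frac{m_\eps(x)}{\log^2\eps}\ge a\Big\}\le d-\frac a\kappa.$$
Moreover, $P(\sup_x\ell_L(x)>L^4)\to0$.
\item Almost surely, $\limsup_{\eps\to0}\mathcal C_\eps/\log^2\eps\le a_*$.
\end{enumerate}
\end{prop}

\begin{proof}
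Let $\mathcal S_L$ be an $L^{-3}e^{-L}$-net of $B(0,L^2)$ in case (i), and of $\T^d$ in case (ii), with $e^{(d+o(1))L}$ points.

(i) By Proposition \ref{tails}, the expected number of $y\in\mathcal S_L$ with $\ell_L(y)\ge a'L^2$ is at most $e^{(d-a'/\kappa+o(1))L}$. Take first $a'>a_*$. By Lemma \ref{reg}, the probability that $\sup_x\ell_L(x)>(a'+o(1))L^2$ is exponentially small, which gives the last assertion. The Borel--Cantelli lemma along the integers $L$ and Lemma \ref{compare} then give the first one.

Take now $0<a'<a$. By Lemma \ref{compare} and (\ref{cont}), almost surely every point of the set in the statement lies, for infinitely many integers $L$, in a ball $B(y,e^{-L})$ with $y\in\mathcal S_L$ and $\ell_L(y)\ge a'L^2$. If $\beta>d-a'/\kappa$, the sum of the $\beta$-th powers of the radii of all these balls has finite expectation. So the dimension is at most $\beta$.

(ii) Let $V>a_*$. Choose $\delta$ with $(1-\delta)V>a_*$, and then $s_0$ so negative that $p_{s_0}\ge1-\delta$ on $\T^d$. Let $|D|=VL^2$. By Proposition \ref{tails}, outside an event of exponentially small probability, $\ell_L>1$ on $\mathcal S_L$. Then every point of $\mathcal S_L$ is within $Le^{-L}$ of $X_L(D)$, by Lemma \ref{reg} (ii). With (\ref{G1}), this gives $\mathcal C_{3Le^{-L}}\le VL^2$. We conclude by the Borel--Cantelli lemma and the monotonicity of $\mathcal C_\eps$.
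\end{proof}

\section{Identification of the limits}

We will show that, by moving the point slightly at each scale, we can make $\sqrt{\ell_s}$ increase or decrease at any speed smaller than $\sqrt{a_*}$. This works only while $\ell_s$ is not too small. So we first prove two results that will serve to start the construction of the thick points and to finish that of the unvisited balls. Both come from the following lemma.

\begin{lema}\label{extinct}
Let $s\ge s_0$, $s+\Lambda\le s'\le2L$ and $0<\theta\le\Lambda^{-2}$. Outside a negligible event, for every $x$,
$$E_s\big[1-e^{-\theta\ell_{s'}(x)}\big]\le\frac{2\ell_s(x)}{\kappa(s'-s)}+\nu.$$
\end{lema}

\begin{proof}
Write $s'-s=n\lambda$, with $n$ an integer and $\lambda\in[\Lambda,2\Lambda]$. Let $\vartheta_0=\theta$ and $\vartheta_{j+1}=\vartheta_j-\frac\kappa2\lambda\vartheta_j^2$. These numbers are positive and $1/\vartheta_{j+1}\ge1/\vartheta_j+\kappa\lambda/2$, so $\vartheta_n\le2/(\kappa(s'-s))$. Let $\mathcal N_u$ be the event that (\ref{G2}) fails at scale $u$. By Theorem \ref{laplace} b), for $u=s'-(j+1)\lambda$,
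$$E_u\,e^{-\vartheta_j\ell_{u+\lambda}(x)}\ge e^{-\vartheta_{j+1}\ell_u(x)}-\nu-1_{\mathcal N_u}.$$
Therefore $E_s\,e^{-\theta\ell_{s'}(x)}\ge1-\vartheta_n\ell_s(x)-n\nu-\sum_uP_s(\mathcal N_u)$.
\end{proof}

\begin{lema}\label{seed}
If $M=\R^d$, then $P(\sup_x\ell_L(x)>\Lambda^6)\to1$.
\end{lema}

\begin{proof}
Let $\theta=\Lambda^{-6}$ and $J=\int_{B(0,L^2)}(1-e^{-\theta\ell_L(x)})\,dx$. Each $\ell_s$ has integral $1$. So Lemma \ref{extinct}, with $s=s_0$, gives $EJ\le C/L$. If $\sup\ell_L\le\Lambda^6$, then $1-e^{-\theta\ell_L}\ge\theta\ell_L/2$, and Lemma \ref{reg} (iii) gives $J\ge\theta/4$ outside a negligible event. This has probability at most $C\Lambda^6/L$.
\end{proof}

\begin{lema}\label{kill}
Fix $\delta\in(0,1)$ and let $s_0\le s\le(1-\delta)L$. Outside a negligible event, for every $x$ with $\ell_s(x)\le\Lambda^7$,
$$P_s\big(X(D)\cap B(x,e^{-L})\ne\emptyset\big)\le C/\Lambda.$$
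\end{lema}

\begin{proof}
Let $m=2d+3$. For $0\le j\le m$, put $u_j=s+j\delta L/(2m)$ and $y_j=\Lambda^{7-7j}$. We use Lemma \ref{extinct} with $\theta=\Lambda^{-2}$. On $\{\ell_{u_j}(x)\le y_j\}$ and outside a negligible event, Markov's inequality gives
$$P_{u_j}\big(\ell_{u_{j+1}}(x)>y_{j+1}\big)\le\frac{Cy_j/L+\nu}{\theta y_{j+1}/2}\le\frac C\Lambda.$$
So, with conditional probability at least $1-C/\Lambda$, we have $\ell_{u_m}(x)\le y_m\le L^{-d-1}$.

Let $B=B(x,4Le^{-L})$. Since $u_m\le(1-\delta/2)L$, on this last event (\ref{cont}) gives
$$E_{u_m}\mu(B)=\int_B\ell_{u_m}(y)\,dy\le CL^{-1}e^{-dL}.$$
On the other hand, suppose that $X(t)\in B(x,e^{-L})$ for some $t\in D$, and that (\ref{G1}) and (\ref{G2}) hold at scale $L$. Then $X(t')\in B$ for all $t'\in D$ with $|t'-t|\le b_L$, so $\mu(B)\ge ce^{-dL}$. Markov's inequality finishes the proof.
\end{proof}

We now come to the main step of the construction.

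\begin{prop}\label{branch}
Fix $\gamma\in\R$ with $\gamma^2<a_*$, and $\delta>0$. There exist an integer $K$ and a number $L_0$ with the following property. Let $L\ge L_0$, $s_0\le s\le L$ and $s'=s+K\Lambda$, and let $x$ be an $\F_s$-measurable point. Outside an event of probability at most $L^{-2}$, if
\begin{equation}\label{range}
\Lambda^3\le\sqrt{\ell_s(x)}\le L^2,
\end{equation}
then $B(x,L^{-3}e^{-s})$ contains at least $\exp\big((d-\gamma^2/\kappa-\delta)(s'-s)\big)$ points $y$ of the lattice $x+e^{-s'}\Z^d$ such that
\begin{equation}\label{speed}
\Big|\sqrt{\ell_{s'}(y)}-\sqrt{\ell_s(x)}-\gamma(s'-s)\Big|\le\delta(s'-s).
\end{equation}
\end{prop}

On the torus, the small ball of the statement is identified with a ball of $\R^d$.

\begin{proof}
Take an integer $K\ge2$ with $K>2(2+|\gamma|)/\delta$, and put $u_j=s+j\Lambda$. We condition on $\F_s$ and assume (\ref{range}). Define
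\begin{equation}\label{trunc}
r_j(y)^2=\int_Dp_{u_j}(y-X_{u_j}(t))\,1_{\{\dist(y,X_{u_j}(t))\le Le^{-u_j}\}}\,dt,\qquad r_j(y)\ge0.
\end{equation}
By Lemma \ref{reg} (ii), $r_j(y)=\sqrt{\ell_{u_j}(y)}+\nu$. Let
$$A_j(y)=\{|r_j(y)-r_{j-1}(y)-\gamma\Lambda|<\delta\Lambda/2\},\qquad I=\frac{(|\gamma|-\delta/2)_+^2}\kappa\le\frac{\gamma^2}\kappa<d.$$

\emph{Step 1. One point.} Suppose that $r_{j-1}(y)\ge\Lambda^2$ and that (\ref{G2}) holds at scale $u_{j-1}$. Write $\ell=\ell_{u_{j-1}}(y)$, $\ell'=\ell_{u_j}(y)$ and $U=(\ell'-\ell)/(2\sqrt\ell)$. For fixed $\alpha\in\R$, Theorem \ref{laplace} with $\theta=\alpha/(2\sqrt\ell)$ gives
$$\log E_{u_{j-1}}e^{\alpha U}=(\kappa\alpha^2/4+o(1))\Lambda.$$
The difference $\sqrt{\ell'}-\sqrt\ell=(\ell+2U\sqrt\ell)^{1/2}-\sqrt\ell$ is increasing in $U$, and equals $U+O(1)$ when $U=O(\Lambda)$. Hence Theorem \ref{GE} yields
\begin{equation}\label{one}
P_{u_{j-1}}(A_j(y))=e^{-I\Lambda+o(\Lambda)},\qquad P_{u_{j-1}}\big(|r_j(y)-r_{j-1}(y)|>\Lambda\big)\le e^{-c\Lambda}.
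\end{equation}
These estimates are uniform, since Theorem \ref{GE} applies along any sequence of admissible data with $L\to\infty$.

\emph{Step 2. Two points.} Let $1\le j<K$ and $\dist(y,y')>L^2e^{-u_j}$. We claim that, outside a negligible event,
\begin{equation}\label{indep}
P_{u_j}\Big(\bigcap_{i=j+1}^KA_i(y)\cap A_i(y')\Big)=P_{u_j}\Big(\bigcap_{i=j+1}^KA_i(y)\Big)\,P_{u_j}\Big(\bigcap_{i=j+1}^KA_i(y')\Big)+\nu.
\end{equation}
Consider the $\F_{u_j}$-measurable set $D_y=\{t\in D:\ \dist(y,X_{u_j}(t))\le3Le^{-u_j}\}$, and similarly $D_{y'}$. By (\ref{G2}), these sets are at distance at least $(L-6)b_{u_j}\ge Rb_{u_j}$. If (\ref{G1}) holds at the scales $u_j,\dots,u_K$, then for $i\ge j$ only the points of $D_y$ contribute to $r_i(y)$ in (\ref{trunc}). So, up to a negligible event, we can replace $D$ by $D_y$ in $r_i(y)$ and by $D_{y'}$ in $r_i(y')$. After this replacement the two intersections are conditionally independent given $\F_{u_j}$. This proves (\ref{indep}).

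\emph{Step 3. The second moment.} Let $S$ be the set of lattice points in $B(x,L^{-3}e^{-s})$. Then $|S|=e^{dK\Lambda+o(\Lambda)}$. By (\ref{cont}) and (\ref{range}), $r_0(y)=\sqrt{\ell_s(x)}+O(1)$ for $y\in S$. Let
$$S_1=\{y\in S:\ |r_1(y)-r_0(y)|\le\Lambda\}.$$
By (\ref{one}) and Markov's inequality, $|S_1|\ge|S|/2$ outside an event of probability $2e^{-c\Lambda}+\nu$. We assume this, condition on $\F_{u_1}$, and discard a negligible event.

Put $A(y)=\bigcap_{j=2}^KA_j(y)$ and $Z=\sum_{y\in S_1}1_{A(y)}$. By the choice of $K$, every point counted by $Z$ satisfies (\ref{speed}). If $y\in S_1$ and $A_2(y),\dots,A_j(y)$ occur, then $r_j(y)\ge\Lambda^3-O(\Lambda)\ge\Lambda^2$. So (\ref{one}) can be applied at each step, and
$$E_{u_1}Z=|S|\,e^{-(K-1)I\Lambda+o(\Lambda)}.$$

Given $y,y'\in S_1$, let $j$ be the first index in $\{1,\dots,K-1\}$ with $\dist(y,y')>L^2e^{-u_j}$, and let $j=K$ if there is none. If $j=1$, the covariance of $1_{A(y)}$ and $1_{A(y')}$ is negligible, by (\ref{indep}). The number of pairs with a given $j\ge2$, the diagonal included, is at most $|S|^2e^{-d(j-1)\Lambda+o(\Lambda)}$. For such a pair, we use (\ref{indep}) and (\ref{one}) for the steps $j+1,\dots,K$, and then (\ref{one}) at the single point $y$ for the steps $2,\dots,j$. This gives
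$$P_{u_1}(A(y)\cap A(y'))\le e^{-2(K-j)I\Lambda-(j-1)I\Lambda+o(\Lambda)}.$$
Consequently,
$$\frac{\Var(Z\mid\F_{u_1})}{(E_{u_1}Z)^2}\le\nu+\sum_{j=2}^Ke^{-(d-I)(j-1)\Lambda+o(\Lambda)}\le e^{-c\Lambda}.$$
By Chebyshev's inequality, $Z\ge\frac12E_{u_1}Z\ge e^{(d-\gamma^2/\kappa-\delta)K\Lambda}$ outside an event of probability $4e^{-c\Lambda}$. For large $L$, all the discarded events have total probability at most $L^{-2}$.
\end{proof}

We can now prove the two main results.

\begin{tma}\label{thick}
Let $d>N\ge1$, let $X$ be a fractional Brownian motion from $\R^N$ to $\R^d$ with $H=N/d$, and let $\mu$ be its occupation measure on $[0,1]^N$. Then, almost surely,
$$\lim_{\eps\to0}\ \sup_{x\in\R^d}\frac{\mu(B(x,\eps))}{\omega_d\,\eps^d\log^2\eps}=a_*=\frac{d^2\omega_N}{2(2\pi)^{d/2}}.$$
Moreover, for each $a\in(0,a_*]$, the set of $a$-thick points is almost surely nonempty and has Hausdorff dimension $d(1-a/a_*)$.
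\end{tma}

\begin{proof}
By Proposition \ref{upper}, it suffices to construct, with probability as close to $1$ as we wish, a nonempty set of $a$-thick points of dimension at least $d-a/\kappa$.

Let $\gamma=\sqrt a$. We use Proposition \ref{branch} with the parameters $(1-\delta)\gamma$ and $\delta$. We let $\delta=\delta(L)$ tend to $0$ so slowly that the corresponding constants satisfy $L_0\le L$ and $K=K(L)\le\Lambda/4$ for all large $L$. Take $L_1$ large and define
$$L_{k+1}=L_k+K(L_k)L_k^{1/10},\qquad n_k=\Big\lceil\exp\Big(\big(d-(1-\delta_k)^2\tfrac a\kappa-\delta_k\big)(L_{k+1}-L_k)\Big)\Big\rceil,$$
where $\delta_k=\delta(L_k)$. Then $L_k\to\infty$, $L_{k+1}/L_k\to1$, and
\begin{equation}\label{count}
\log(n_1\cdots n_{k-1})=(d-a/\kappa+o(1))L_k.
\end{equation}

Consider the tree whose root is generation $1$ and in which each vertex of generation $k$ has $n_k$ children. Let $\mathbf m$ be the uniform measure on its rays. We attach points of $\R^d$ to some of the vertices, in such a way that the points of generation $k$ are $\F_{L_k}$-measurable and satisfy (\ref{range}) with $s=L=L_k$.

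By Lemma \ref{seed} and Proposition \ref{upper} (i), with probability tending to $1$ as $L_1\to\infty$ there is a rational point that can be attached to the root. We take the first one in a fixed enumeration. Suppose that a vertex of generation $k$ has a point $x$. If the conclusion of Proposition \ref{branch} holds at $x$, with $s=L=L_k$, we attach to its children the first $n_k$ of the points $y$, in lexicographic order. Otherwise its descendants receive no points. Condition (\ref{range}) is preserved. Indeed, by (\ref{speed}), $\sqrt\ell$ increases by an amount between $\frac\gamma2(L_{k+1}-L_k)$ and $2\gamma(L_{k+1}-L_k)$, while $L^{3/10}$ increases by less and $L^2$ by more.

Let $\mathcal R$ be the closed set of rays all of whose vertices have points. The construction fails at a given vertex of generation $k$ with probability at most $L_k^{-2}$, and $\sum_kL_k^{-2}\to0$ as $L_1\to\infty$. By Fubini's theorem, $E\,\mathbf m(\mathcal R)\to1$. Hence $P(\mathbf m(\mathcal R)>0)\to1$.

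The points $x_k$ along a ray of $\mathcal R$ converge to a point $x_\infty$, and $|x_\infty-x_k|\le2L_k^{-3}e^{-L_k}$. Summing (\ref{speed}) and using (\ref{cont}), we get $\ell_{L_k}(x_\infty)/L_k^2\to a$. Almost surely, the conclusion of Lemma \ref{compare} holds with $L=L_k$ for all large $k$. The corresponding intervals of values of $\log(1/\eps)$ overlap, because $K\le\Lambda/4$. So $x_\infty$ is $a$-thick.

Finally, two rays of $\mathcal R$ that first differ at generation $j$ have limits at distance at least $e^{-L_j}/2$. So a set of diameter less than $e^{-L_k}/2$ has mass at most $(n_1\cdots n_{k-1})^{-1}$ for the image of $\mathbf m|_{\mathcal R}$. By (\ref{count}), the relation $L_{k+1}/L_k\to1$ and the mass distribution principle, the set of limits has dimension at least $d-a/\kappa$ whenever $\mathbf m(\mathcal R)>0$.
\end{proof}

\begin{tma}\label{cover}
Let $d>N\ge1$ and $H=N/d$. The cover time of $\T^d$ by the fractional Brownian motion satisfies, almost surely,
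$$\lim_{\eps\to0}\frac{\mathcal C_\eps}{\log^2\eps}=a_*=\frac{d^2\omega_N}{2(2\pi)^{d/2}}.$$
\end{tma}

\begin{proof}
The upper bound is Proposition \ref{upper} (ii). Let $0<V<a_*$. Choose $\gamma\in(-\sqrt{a_*},0)$ and $\delta\in(0,\frac12)$ such that
\begin{equation}\label{choice}
\sqrt{(1+\delta)V}<(|\gamma|-\delta)(1-2\delta).
\end{equation}
Then choose $s_0$ such that $p_{s_0}\le1+\delta$ on $\T^d$. Let $|D|=VL^2$, let $K$ be given by Proposition \ref{branch}, and put $\sigma_k=s_0+kK\Lambda$.

Start at $x_0=0$, where $\sqrt{\ell_{\sigma_0}(x_0)}\le\sqrt{(1+\delta)V}\,L$. As long as $\ell_{\sigma_k}(x_k)\ge\Lambda^6$, we use Proposition \ref{branch} to select an $\F_{\sigma_{k+1}}$-measurable point $x_{k+1}$ with
$$\sqrt{\ell_{\sigma_{k+1}}(x_{k+1})}\le\sqrt{\ell_{\sigma_k}(x_k)}-(|\gamma|-\delta)K\Lambda.$$
By (\ref{choice}), for large $L$ the scales reached in this way do not exceed $(1-\delta)L$. So there are at most $L$ selections, and the probability that one of them fails is at most $1/L$.

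If none fails, we stop at an index $k$ with $\sigma_k\le(1-\delta)L$ and $\ell_{\sigma_k}(x_k)<\Lambda^6$. The events of stopping at the different indices $k$ are disjoint, and each belongs to the corresponding $\F_{\sigma_k}$. Applying Lemma \ref{kill} on each of them, we find that $X(D)$ misses some ball of radius $e^{-L}$ with probability at least $1-CL^{-1/10}$. Therefore
$$P\big(\mathcal C_{e^{-L}}<VL^2\big)\le CL^{-1/10}.$$
This is summable along $L=n^{20}$, and the ratio of consecutive terms of this sequence tends to $1$. By the Borel--Cantelli lemma and the monotonicity of $\mathcal C_\eps$, we obtain $\liminf_{\eps\to0}\mathcal C_\eps/\log^2\eps\ge V$ almost surely.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{cluster}]
We use the inductive method of \cite{dobrushin}. Let $B=2^{\Delta+1}\Delta^2$, $q_0=1/(4B)$ and $C_0=2B$. We argue by induction on $|S|$, starting from $\Xi(\emptyset)=1$.

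Let $Q\in S$. Expand $\prod_{Q'\in S}(1+\eta_{Q'})$ as a sum over the subsets of $S$, and classify the subsets that contain $Q$ by the connected component $\Gamma$ of $Q$. Let $\Gamma^+$ be the union of $\Gamma$ and its neighbors. By independence,
$$\Xi(S)=\Xi(S\setminus\{Q\})+\sum_{\substack{\Gamma\text{ connected}\\ Q\in\Gamma\subset S}}E\Big[\prod_{Q'\in\Gamma}\eta_{Q'}\Big]\,\Xi(S\setminus\Gamma^+).$$
We pass from $S\setminus\{Q\}$ to $S\setminus\Gamma^+$ by removing at most $(\Delta+1)|\Gamma|$ vertices. So the induction hypothesis gives
$$|\Xi(S\setminus\Gamma^+)|\le2^{(\Delta+1)|\Gamma|}\,|\Xi(S\setminus\{Q\})|.$$
There are at most $\Delta^{2m}$ connected sets of size $m$ that contain $Q$, since each is the range of a walk of length $2(m-1)$ that starts at $Q$ and goes around a spanning tree. Hence
$$\Big|\frac{\Xi(S)}{\Xi(S\setminus\{Q\})}-1\Big|\le e_Q\sum_{m\ge1}B^mq_0^{m-1}\le C_0e_Q\le\frac12.$$
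In particular $\Xi(S)\ne0$, and the induction is complete.
\end{proof}

\end{document}
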